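\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand\N{\mathbb{N}}
\newcommand\T{\mathbb{T}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\dd{\,\mathrm{d}}
\newcommand\eps{\varepsilon}
\newcommand\cT{\mathcal{T}}
\newcommand\cV{\mathcal{V}}
\newcommand\cS{\mathcal{S}}
\newcommand\cR{\mathcal{R}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title[Generic growth of Sobolev norms for NLS and DNLS]{Generic growth of Sobolev norms for subcritical defocusing Schrödinger equations on the three-dimensional torus and for their discretizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
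We show that unbounded Sobolev orbits are generic, above the energy space, for a class of defocusing energy-subcritical Schrödinger equations on $\T^3$. Let $4<p<5$ and $1<s<\frac32-\frac2p$. The nonlinearity $|u|^{p-1}u$ can be multiplied by a smooth function of $|u|^2$, growing as slowly as one wishes, in such a way that a Baire generic datum of $H^s$ has a global solution which is unbounded in $H^s$. A generic such modification has this property. For the same equations and generic data, the finite difference approximations have no $H^s$ bound that is uniform in time and in the mesh size. The proof combines a smoothing estimate in the Wiener algebra with the growth of Sobolev norms for the continuous resonant equation on $\R^3$, both established here.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the defocusing nonlinear Schrödinger equation
\begin{equation}\label{NLS}\tag{NLS}
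i\partial_t u+\Delta u=f(|u|^2)u,\qquad u(0)=u_0,
\end{equation}
on $\T^3=(\R/2\pi\Z)^3$, where $f$ is nonnegative and nondecreasing, and about its discrete version
\begin{equation}\label{DNLS}\tag{DNLS}
i\partial_t u_h+\Delta_h u_h=f(|u_h|^2)u_h,\qquad 
\Delta_h w(x)=\sum_{j=1}^3\frac{w(x+he_j)+w(x-he_j)-2w(x)}{h^2},
\end{equation}
on the periodic grid $\T^3_h=(h\Z/2\pi\Z)^3$, where $2\pi/h\in\N^*$. Mass and energy control the $H^1$ norm for both equations. Growth of an $H^s$ norm with $s>1$ therefore signals a migration of energy towards high frequencies, known as \emph{weak turbulence}.

Polynomial upper bounds on this growth go back to Bourgain \cite{B96} and Staffilani \cite{St}, and were obtained on compact surfaces by Planchon, Tzvetkov and Visciglia \cite{PTV}. On infinite lattices, polynomial bounds that are uniform in $h$ are due to Bernier \cite{Be} for the cubic equation in dimension one, and to Chauleur \cite{Cha} for all odd defocusing powers in dimensions one and two. In \cite{Cha} they determine how the error in the continuum limit depends on time. Such estimates leave open whether the norms grow at all. Bourgain \cite{B00} asked whether unbounded orbits exist on a torus, and Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} also raised the question of whether they are generic.

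On the first question, \cite{CKSTT} gives arbitrarily large finite growth for the cubic equation on $\T^2$, later quantified in \cite{GK}. Unbounded orbits were then found for nonlocal truncations of the cubic nonlinearity by Hani \cite{Ha}, and on $\R\times\T^2$ by Hani, Pausader, Tzvetkov and Visciglia \cite{HPTV}. Very recently Chen \cite{Chen} constructed, for each $s>1$, a solution of the cubic equation on $\T^2$ whose $H^s$ norm tends to infinity. It is a special solution, built around solutions of the one-dimensional equation.

We study the second question. Hani \cite{Ha} observed that genericity follows from Baire's theorem once large growth can be triggered near each point of a dense set of data. For Schrödinger equations on tori, such instabilities have been found near explicit solutions: zero \cite{CKSTT}, and plane waves and finite gap tori when $s<1$ \cite{Ha,GHHMP}. Gérard and Grellier \cite{GG} proved genericity for the cubic Szeg\H{o} equation, whose solutions are all described by complete integrability. Without integrability, one has to perturb a solution about which nothing is known, over times far too long for Gronwall's lemma to keep track of it.

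We overcome this difficulty for the parameters
\begin{equation}\label{parameters}
4<p<5,\qquad 1<s<\frac32-\frac2p,
\end{equation}
at the price of a generic modification of $f$ at large amplitudes. For $f(\rho)=\rho^{(p-1)/2}$ the modification is an arbitrarily slowly growing factor. The equation stays local, autonomous, defocusing and energy-subcritical, and keeps its gauge and translation symmetries. We know of no published result on generic unboundedness in $H^s$, $s>1$, for an equation of this type on a compact manifold.

The argument runs as follows. To an arbitrary smooth datum we add a bubble of width $1/N$ and height $A=N^{3/2-s}$, which is small in $H^s$. To $f$ we add a smooth step located at $|u|\sim A$. The linear flow refocuses the bubble at rational multiples of $2\pi$, and at each refocusing the step deforms it slightly. The accumulated deformations follow an effective equation on $\R^3$, for which we prove arbitrarily large growth. The rest of the solution is never tracked. We only show that, as long as the $H^s$ norm stays bounded, it cannot focus quickly enough to interfere.

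Section~\ref{results_section} contains the notation and the statements. Section~\ref{smoothing_section} treats the Cauchy problem and the smoothing estimate that controls the rest of the solution. Section~\ref{resonant_section} deals with the effective equation. Theorems~\ref{main_theorem} and~\ref{discrete_theorem} are proved in Sections~\ref{instability_section} and~\ref{discrete_section}, and Appendix~\ref{appendix_section} collects some standard inequalities.

\section{Functional setting and main results}\label{results_section}

\subsection{Function spaces}
We fix $(p,s)$ as in \eqref{parameters} and put
\[ \nu=\tfrac32-s,\qquad\text{so that}\qquad \nu<\tfrac12,\qquad 2<p\nu<\tfrac52. \]
On $\T^3$ we write $u=\sum_k\widehat u(k)e^{ik\cdot x}$ and $\|u\|_{H^r}=\|(1-\Delta)^{r/2}u\|_{L^2}$. On $\R^3$ we write $\mathcal F\psi(\xi)=\int\psi(x) e^{-ix\cdot\xi}\dd x$ and $\|\psi\|_{\dot H^r}=\|(-\Delta)^{r/2}\psi\|_{L^2}$, and $\cS$ is the Schwartz space. We set $\delta_yu=u(\cdot+y)-u$ and $\langle z\rangle=(1+|z|^2)^{1/2}$.

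Let $\chi:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. The operator $P_{\le\lambda}$ has symbol $\chi(|k|/\lambda)$. We put $P_1=P_{\le1}$ and $P_\lambda=P_{\le\lambda}-P_{\le\lambda/2}$ for dyadic $\lambda\ge2$.

The letter $I$ denotes a compact time interval of length at most $2\pi$. The space $X^r(I)$ consists of the $u\in C(I;H^r(\T^3))$ with
\[ \|u\|_{X^r(I)}=\|u\|_{L^\infty(I;H^r)}+\|(i\partial_t+\Delta)u\|_{L^1(I;H^r)}<\infty. \]
By Duhamel's formula, such a function is a superposition of free waves truncated in time. Hence space-time estimates for $e^{it\Delta}\varphi$ in terms of $\|\varphi\|_{H^r}$ extend to $X^r(I)$.

On the grid, $\|w\|_{L^2_h}^2=h^3\sum_x|w(x)|^2$ and $\|w\|_{H^r_h}=\|(1-\Delta_h)^{r/2}w\|_{L^2_h}$. We discretize a function $u$ on $\T^3$ by
\[ Q_hu(x)=\sum_{|k|_\infty<\pi/h}\widehat u(k)e^{ik\cdot x},\qquad x\in\T^3_h. \]
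Then $\|Q_hu\|_{H^r_h}\le\|u\|_{H^r}$ for $r\ge0$.

\subsection{Nonlinearities}
Write $F_f(z)=f(|z|^2)z$. A nondecreasing function $f:[0,\infty)\to[0,\infty)$ is \emph{of order $p$} if $F_f$ is $C^2$ on $\C=\R^2$ and
\begin{equation}\label{order}
|DF_f(z)|+\langle z\rangle|D^2F_f(z)|\le C_0\langle z\rangle^{p-1}.
\end{equation}
We fix a reference function $f_*$ of order $p$, for instance $f_*(\rho)=\rho^{(p-1)/2}$ or $f_*(\rho)=\rho$. We also fix $\rho_0\ge1$, and a nondecreasing unbounded function $\ell$ with $1\le\ell(\rho)\le\log(e+\rho)$. The number $\rho_0$ may be arbitrarily large, and $\ell$ may grow arbitrarily slowly.

Let $\cV$ be the set of nondecreasing $V\in C^\infty([0,\infty))$ that vanish on $[0,\rho_0]$ and satisfy
\[ \rho^kV^{(k)}(\rho)=o\big(\rho^{\frac{p-1}2}\ell(\rho)\big)\quad\text{as }\rho\to\infty,\qquad\text{for all }k\ge0. \]
The seminorms $|V|_k=\sup_{\rho\ge1}\rho^{k-\frac{p-1}2}|V^{(k)}(\rho)|/\ell(\rho)$ make $\cV$ a complete metric space. Functions that are constant for large $\rho$ are dense in $\cV$, since $\int_0^\rho\chi(r/L)V'(r)\dd r$ tends to $V$ as $L\to\infty$. For $V\in\cV$, the function $f_*+V$ is of order $\bar p=(p+5)/2<5$, with a constant that is locally bounded in $V$.

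\subsection{Main results}
Let $f=f_*+V$ with $V\in\cV$. By Proposition~\ref{cauchy_prop} below, each $u_0\in H^s(\T^3)$ gives a global solution $u\in C(\R;H^s)$ of \eqref{NLS}, which is bounded in $H^1$.

\begin{theorem}\label{main_theorem}
Let $(p,s)$ satisfy \eqref{parameters}. There is a dense $G_\delta$ subset $\cV_{\mathrm{gen}}$ of $\cV$ with the following property. If $V\in\cV_{\mathrm{gen}}$ and $f=f_*+V$, then the data $u_0$ for which the solution of \eqref{NLS} satisfies
\[ \limsup_{t\to+\infty}\|u(t)\|_{H^s(\T^3)}=+\infty \]
form a dense $G_\delta$ subset of $H^s(\T^3)$.
\end{theorem}

Let us make the scope of this statement precise.
\begin{itemize}
\item For $f_*(\rho)=\rho^{(p-1)/2}$ and $|V|_0\le1$, we get nonlinearities with
$|u|^{p-1}\le f(|u|^2)\le(1+\ell(|u|^2))|u|^{p-1}$.
For $f_*(\rho)=\rho$, we get smooth nonlinearities that equal the cubic one for $|u|^2\le\rho_0$.
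\item The data need not be small, or close to any special solution. Every nonempty open subset of $H^s$ contains data with unbounded orbits.
\item We do not prove that $V=0$ has this property, so the theorem does not cover an exact power. We need the step to act faster than the rest of the nonlinearity by a factor tending to infinity, however slowly. We also obtain no rate of growth.
\end{itemize}

Our second result shows that, for these equations, estimates on discrete Sobolev norms of the kind proved in \cite{Be,Cha} cannot be uniform in both $h$ and $t$, even for a fixed datum.

\begin{theorem}\label{discrete_theorem}
Let $V\in\cV_{\mathrm{gen}}$ and $f=f_*+V$. For $u_0$ in a dense $G_\delta$ subset of $H^s(\T^3)$, the solutions of \eqref{DNLS} with $u_h(0)=Q_hu_0$ satisfy
\[ \limsup_{h\to0}\ \sup_{t\ge0}\|u_h(t)\|_{H^s_h}=+\infty. \]
\end{theorem}

The growth itself comes from the continuous resonant equation of \cite{FGH,BGHS},
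\begin{equation}\label{CR}\tag{CR}
i\partial_\tau\varphi=\cT(\varphi):=\int_\R e^{-i\sigma\Delta}\big(|e^{i\sigma\Delta}\varphi|^2e^{i\sigma\Delta}\varphi\big)\dd\sigma\qquad\text{on }\R^3.
\end{equation}

\begin{theorem}\label{CR_theorem}
For every $1<r<2$ and $K>0$ there is a solution $\varphi\in C([0,\tau_*];H^2(\R^3))$ of \eqref{CR} such that $\|\varphi(\tau_*)\|_{\dot H^r}>K\|\varphi(0)\|_{\dot H^r}$.
\end{theorem}

\section{Smoothing in the Wiener algebra}\label{smoothing_section}

\subsection{The Cauchy problem}

\begin{lemma}\label{strichartz_lemma}
The following estimates hold on $I\times\T^3$:
\begin{align}
\|u\|_{L^qL^\infty}&\lesssim\|u\|_{X^1}, && \tfrac{10}3<q<4,\label{str_a}\\
\|u\|_{L^{2/\nu}L^\infty}+\|u\|_{L^\infty L^{3/\nu}}&\lesssim\|u\|_{X^s},\label{str_b}\\
\|\delta_yu\|_{L^qL^4}&\lesssim|y|^{s-\frac34+\frac2q}\|u\|_{X^s}, && 4\le q\le\infty,\ y\in\R^3.\label{str_c}
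\end{align}
\end{lemma}

\begin{proof}
We may take $u=e^{it\Delta}\varphi$. By \eqref{torus_strichartz}, Bernstein's inequality and interpolation,
\[ \|P_\lambda u\|_{L^qL^\infty}\lesssim\lambda^{\frac32-\frac2q}\|P_\lambda\varphi\|_{L^2}\quad(q>\tfrac{10}3),\qquad
\|P_\lambda u\|_{L^qL^4}\lesssim\lambda^{\frac34-\frac2q}\|P_\lambda\varphi\|_{L^2}\quad(q\ge4). \]
Summing the first bound gives \eqref{str_a}. The second gives \eqref{str_c}, because $\|P_\lambda\delta_y\varphi\|_{L^2}\lesssim\min(1,\lambda|y|)\lambda^{-s}\|\varphi\|_{H^s}$ and $0<s-\frac34+\frac2q<1$.

The second term in \eqref{str_b} is bounded by Sobolev embedding. For the first, assume $\|\varphi\|_{H^s}=1$ and let $b(t)=\sup_\lambda\lambda^{s-1}\|P_\lambda u(t)\|_{L^\infty}$. The first bound with $q=4$ gives $\int_Ib^4\lesssim\sum_\lambda\lambda^{4s}\|P_\lambda\varphi\|^4_{L^2}\lesssim1$. It remains to note that
\[ \|u(t)\|_{L^\infty}\lesssim\sum_\lambda\min\big(\lambda^\nu,\lambda^{1-s}b(t)\big)\lesssim b(t)^{2\nu}.\qedhere \]
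\end{proof}

\begin{proposition}\label{cauchy_prop}
Let $V\in\cV$, $f=f_*+V$ and $u_0\in H^r(\T^3)$ with $1\le r\le2$. Then \eqref{NLS} has a unique global solution belonging to $X^r(I)$ for all $I$. It satisfies
\[ \sup_{t\in\R}\|u(t)\|_{H^1}\le C,\qquad \|u\|_{X^r(I)}\le C\|u\|_{L^\infty(I;H^r)}, \]
where $C$ depends only on upper bounds for $\|u_0\|_{H^1}$ and $|V|_0+|V|_1+|V|_2$. For each $t$, the map $(V,u_0)\mapsto u(t)$ is continuous from $\cV\times H^1$ to $L^2$.
\end{proposition}

\begin{proof}
The argument is the usual one, as in \cite{BGT}. Fix $q\in(\bar p-1,4)$ and put $\gamma=1-(\bar p-1)/q>0$. Lemma~\ref{moser_lemma} and \eqref{str_a} give
\begin{align*}
\|F_f(u)\|_{L^1H^r}&\lesssim|I|^\gamma(1+\|u\|_{X^1})^{\bar p-1}\|u\|_{L^\infty H^r},\\
\|F_f(u)-F_f(v)\|_{L^1L^2}&\lesssim|I|^\gamma(1+\|u\|_{X^1}+\|v\|_{X^1})^{\bar p-1}\|u-v\|_{L^\infty L^2}.
\end{align*}
So the Duhamel map is a contraction, for the $X^0$ distance, on the intersection of a ball of $X^1(I)$ with a ball of $X^r(I)$. The admissible length of $I$ depends on $u_0$ only through $\|u_0\|_{H^1}$. Uniqueness and continuity follow from the second estimate and from $|F_V(z)-F_{\widetilde V}(z)|\lesssim|V-\widetilde V|_0\langle z\rangle^{\bar p-1}|z|$.

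Solutions in $H^2$ conserve the mass and the energy $\int_{\T^3}\big(|\nabla u|^2+\int_0^{|u|^2}f\big)$. The potential energy is nonnegative and is controlled by the $H^1$ norm. This gives the $H^1$ bound, which extends to all data by approximation. We conclude by iterating the local result.
\end{proof}

\subsection{A bilinear estimate}
For $G\in L^1(I;L^2)$ and $\lambda\ge1$, we measure the Duhamel integral of $G$ by
\[ [G]_\lambda=\sum_{|\xi|\le\lambda}\Big|\int_Ie^{it|\xi|^2}\widehat G(t,\xi)\dd t\Big|. \]
The Cauchy--Schwarz inequality gives
\begin{equation}\label{trivial}
[G]_\lambda\lesssim\lambda^{3/2}\|G\|_{L^1L^2}.
\end{equation}
For a product with a low frequency function we can gain half a power of $\lambda$.

\begin{lemma}\label{bilinear_lemma}
Let $1\le K\le2\lambda$. Let $b\in L^2(I\times\T^3)$ have spatial spectrum in $\{|k|\le K\}$, and let $b_0(t)$ be its spatial mean. Then
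\[ [(b-b_0)z]_\lambda+[b\overline z]_\lambda\lesssim K\lambda\,\|b\|_{L^2(I\times\T^3)}\|z\|_{X^0(I)}. \]
\end{lemma}

\begin{proof}
Time cutoffs can be absorbed in $b$, so we may take $z=e^{it\Delta}\zeta$. For $m\in\Z$ let $\widetilde b(k,m)=\int_I\widehat b(t,k)e^{imt}\dd t$. Bessel's inequality gives $\|\widetilde b\|_{\ell^2}\lesssim\|b\|_{L^2}$. Each of the two quantities is at most
\[ \sum_{|k|\le K}\sum_{m\in\Z}|\widetilde b(k,m)|\sum_{\substack{|\eta|\le3\lambda\\ \omega(k,\eta)=m}}|\widehat\zeta(\eta)|. \]
In the first case $k\neq0$ and $\omega=|k+\eta|^2-|\eta|^2$. In the second case $\omega=|k-\eta|^2+|\eta|^2$. Apply Cauchy--Schwarz in $(k,m)$, expand the square, and use $2|\widehat\zeta(\eta)\widehat\zeta(\eta')|\le|\widehat\zeta(\eta)|^2+|\widehat\zeta(\eta')|^2$. This bounds the sum by $C\mathcal N^{1/2}\|b\|_{L^2}\|\zeta\|_{L^2}$, where
\[ \mathcal N=\max_{|\eta|\le3\lambda}\#\{(k,v):\ |k|\le K,\ |v|\le6\lambda,\ \omega(k,\eta+v)=\omega(k,\eta)\} \]
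and $k=0$ is again excluded in the first case. We show that $\mathcal N\lesssim K^2\lambda^2$, using Lemma~\ref{counting_lemma}.

In the first case the equation is $k\cdot v=0$. Hence
\[ \mathcal N\lesssim\sum_{0<|k|\le K}\Big(\lambda+\lambda^2\frac{\gcd(k)}{|k|}\Big)\lesssim K^3\lambda+K^2\lambda^2. \]
In the second case the equation is $k\cdot v=|\eta+v|^2-|\eta|^2$. It forces $\big||\eta+v|^2-|\eta|^2\big|\le6K\lambda$. The unit cubes centred at these points $\eta+v$ lie in a shell $\{||x|^2-|\eta|^2|\le CK\lambda\}$, whose volume is $O(K\lambda^2)$. So there are $O(K\lambda^2)$ possible $v$. Counting the $k$ for each $v$, with $v=0$ treated apart, we get
\[ \mathcal N\lesssim K^3+K\lambda^2\cdot K+K^2\sum_{0<|v|\le6\lambda}\frac{\gcd(v)}{|v|}\lesssim K^2\lambda^2.\qedhere \]
\end{proof}

\subsection{The smoothing estimate}
Let $f_0$ be of order $p$. Put $F_0=F_{f_0}$, $\alpha=\partial_zF_0$ and $\beta=\partial_{\bar z}F_0$. The function $\alpha(z)=f_0(|z|^2)+|z|^2f_0'(|z|^2)$ is real and depends only on $|z|$. Given $u$, we write $\alpha_0(t)$ for the spatial mean of $\alpha(u(t))$.

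In dimension one, the Duhamel term is smoother than the solution once a phase rotation has been removed \cite{ET}. The next proposition is a three-dimensional substitute for this fact. Its exponent $p\nu-2$ is smaller than the exponent in the bound $\sum_{|\xi|\le\lambda}|\widehat u(\xi)|\lesssim\lambda^\nu\|u\|_{H^s}$.

\begin{proposition}\label{smoothing_prop}
If $\|u\|_{X^s(I)}\le M$, then for all $\lambda\ge1$,
\[ [F_0(u)-\alpha_0u]_\lambda\le C(f_0,M)\,\lambda^{p\nu-2}. \]
\end{proposition}

\begin{proof}
The mode $\xi=0$ contributes $O(1)$. Since $p\nu>2$, it is enough to estimate the sum over an annulus $\lambda/2<|\xi|\le\lambda$ with $\lambda$ dyadic. On this annulus the symbol of the discrete Laplacian
\[ D_\lambda=\lambda^{-2}\Delta_{1/\lambda}=\sum_{y=\pm e_j/\lambda}\delta_y \]
is bounded away from zero. So it suffices to bound $[D_\lambda(F_0(u)-\alpha_0u)]_\lambda$. Let $z=D_\lambda u$ and $\mu(t)=1+\|u(t)\|_{L^\infty}$. Then $\|z\|_{X^0}\lesssim\lambda^{-s}$, and $\|\mu\|_{L^{2/\nu}}\lesssim1$ by \eqref{str_b}. Taylor's formula gives
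\begin{equation}\label{taylor}
D_\lambda(F_0(u)-\alpha_0u)=(\alpha(u)-\alpha_0)z+\beta(u)\overline z+O\Big(\mu^{p-2}\sum_{y=\pm e_j/\lambda}|\delta_yu|^2\Big).
\end{equation}

\emph{Terms with two differences.} Define $q$ by $\frac2q=1-\frac{(p-2)\nu}2$. As $1<(p-2)\nu<\frac32$, we have $4<q<8$. Hölder's inequality and \eqref{str_c} give
\begin{equation}\label{two_differences}
\|\mu^{p-2}\,\delta_yu\,\delta_{y'}u\|_{L^1L^2}\lesssim(|y||y'|)^{\frac74-\frac{p\nu}2}.
\end{equation}
By \eqref{trivial}, the remainder in \eqref{taylor} therefore contributes $O(\lambda^{\frac32-\frac72+p\nu})=O(\lambda^{p\nu-2})$. The operator $P_{\le\lambda}$ is the convolution over $\R^3$ with $\lambda^3\mathcal K(\lambda\,\cdot)$, where $\mathcal K\in\cS$ is even and has integral one. Thus
\[ |(1-P_{\le\lambda})\alpha(u)|+|(1-P_{\le\lambda})\beta(u)|\lesssim\mu^{p-2}\int_{\R^3}\lambda^3|\mathcal K(\lambda y)|\,|\delta_yu|\dd y. \]
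By \eqref{two_differences} and \eqref{trivial} again, we may replace $\alpha(u)$ and $\beta(u)$ in \eqref{taylor} by $P_{\le\lambda}\alpha(u)$ and $P_{\le\lambda}\beta(u)$, with an error $O(\lambda^{p\nu-2})$.

\emph{Low frequency coefficients.} Let $b$ denote $\alpha(u)$ or $\beta(u)$, so that $|b|+|\nabla b|\lesssim\langle u\rangle^{p-2}(\langle u\rangle+|\nabla u|)$. By Sobolev embedding, $\langle u\rangle+|\nabla u|$ is bounded in $L^{3/(1+\nu)}$ and $\langle u\rangle$ is bounded in $L^{3/\nu}$. We write $\langle u\rangle^{p-2}\le\mu^{1/\nu}\langle u\rangle^{p-2-1/\nu}$ and apply Hölder's inequality to get
\[ \|b(t)\|_{W^{1,r}}\lesssim\mu(t)^{1/\nu},\qquad\frac3r=\big((p-2)\nu-1\big)+(1+\nu)=(p-1)\nu\in\big(\tfrac32,2\big). \]
Since $\mu^{1/\nu}$ is bounded in $L^2(I)$, Bernstein's inequality yields $\|P_Kb\|_{L^2(I\times\T^3)}\lesssim K^{(p-1)\nu-5/2}$. By Lemma~\ref{bilinear_lemma}, the remaining terms contribute at most a constant times
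\[ \sum_{K\le\lambda\ \mathrm{dyadic}}K\lambda\cdot K^{(p-1)\nu-\frac52}\lambda^{-s}\lesssim\lambda^{1-s+(p-1)\nu-\frac32}=\lambda^{p\nu-2}.\qedhere \]
\end{proof}

\section{Growth of Sobolev norms for the resonant equation}\label{resonant_section}

\subsection{Local theory}
Let $G:\C\to\C$ be a $C^2$ function with
\begin{equation}\label{cubic_bounds}
|D^jG(z)|\le C_1|z|^{3-j},\qquad j=0,1,2.
\end{equation}
On $\R^3$ we put $\cT_G(\varphi)=\int_\R e^{-i\sigma\Delta}G(e^{i\sigma\Delta}\varphi)\dd\sigma$ and $\|\varphi\|_Z=\|e^{i\sigma\Delta}\varphi\|_{L^2(\R;L^\infty)}$. By \eqref{euclid_strichartz}, $\|\varphi\|_Z\lesssim\|\varphi\|_{H^1}$. Lemma~\ref{moser_lemma} and \eqref{cubic_bounds} give
\begin{equation}\label{T_bounds}
\|\cT_G(\varphi)\|_{H^2}\lesssim\|\varphi\|_Z^2\|\varphi\|_{H^2},\qquad
\|\cT_G(\varphi)-\cT_G(\psi)\|_{L^2}\lesssim(\|\varphi\|_Z^2+\|\psi\|_Z^2)\|\varphi-\psi\|_{L^2},
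\end{equation}
with constants depending only on $C_1$. By contraction in the $L^2$ distance on a ball of $H^2$, the equation $i\partial_\tau\varphi=\cT_G(\varphi)$ has a unique maximal solution in $C_\tau H^2\cap C^1_\tau L^2$ for each $H^2$ datum. The solution can be continued as long as its $Z$ norm stays bounded.

\subsection{A finite-dimensional system}
For $n\in\Z^2$, let $\Gamma(n)$ be the set of triples in $\Z^2$ with $n_1-n_2+n_3=n$ and $|n_1|^2-|n_2|^2+|n_3|^2=|n|^2$. Let $\Gamma'(n)$ be the subset where $n_1\neq n$ and $n_3\ne n$. We use the following results of \cite[Section 2, Propositions 2.1 and 2.2]{CKSTT}.
\begin{itemize}
\item For $r>1$ there are disjoint finite sets $\Lambda_1,\dots,\Lambda_J\subset\Z^2$ of equal cardinality with two properties. First, if $\Sigma_j=\sum_{n\in\Lambda_j}|n|^{2r}$, the ratio $\Sigma_{J-2}/\Sigma_3$ is as large as we wish. (Consecutive $\Sigma_j$ differ by a factor at most $2^{r-1}$, so this is the same as asking that $\Sigma_J/\Sigma_1$ be large.) Second, suppose that $v_n=c_j$ on $\Lambda_j$ and $v_n=0$ outside $\Lambda=\bigcup_j\Lambda_j$. Then $\sum_{\Gamma'(n)}v_{n_1}\overline{v_{n_2}}v_{n_3}$ equals $2\overline{c_j}(c_{j-1}^2+c_{j+1}^2)$ for $n\in\Lambda_j$, and vanishes for $n\notin\Lambda$. Here $c_0=c_{J+1}=0$.
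\item For every small $\epsilon>0$, the toy model $i\dot b_j=|b_j|^2b_j-2\overline{b_j}(b_{j-1}^2+b_{j+1}^2)$, $1\le j\le J$, has a solution and a time $\tau_1>0$ with $|b_3(0)|\ge1-\epsilon$ and $|b_{J-2}(\tau_1)|\ge1-\epsilon$. All other components of $b(0)$ and $b(\tau_1)$ have modulus at most $\epsilon$. The quantity $\sum_j|b_j|^2$ is conserved.
\end{itemize}

Our limit system is not the resonant system of $\T^2$, because it contains an additional self-interaction.

\begin{lemma}\label{toy_lemma}
For all $r>1$ and $K>0$, the system
\begin{equation}\label{limit_system}
i\dot v_n=\sum_{\Gamma(n)}v_{n_1}\overline{v_{n_2}}v_{n_3}+2|v_n|^2v_n,\qquad n\in\Z^2,
\end{equation}
has a solution supported in a finite set $\Lambda$ such that $\sum|n|^{2r}|v_n(\tau_1)|^2>K\sum|n|^{2r}|v_n(0)|^2$ for some $\tau_1>0$.
\end{lemma}

\begin{proof}
The right-hand side equals $2\|v\|_{\ell^2}^2v_n+|v_n|^2v_n+\sum_{\Gamma'(n)}v_{n_1}\overline{v_{n_2}}v_{n_3}$. Let $b$ solve the toy model and let $m=\#\Lambda_1\sum_j|b_j|^2$. Put $v_n=i^je^{-2im\tau}b_j$ for $n\in\Lambda_j$. The factors $i^j$ reverse the sign of the coupling terms, so $v$ solves \eqref{limit_system}. As $\epsilon\to0$, the ratio of the two weighted sums tends to $\Sigma_{J-2}/\Sigma_3$.
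\end{proof}

\subsection{Proof of Theorem \ref{CR_theorem}}
We superpose thin wave packets which disperse in one direction long before they separate in the two others. As on $\R\times\T^2$ \cite{HPTV}, one-dimensional dispersion gives a logarithmically large interaction. Our packets interact with each other for $L<|\sigma|<L^2$, and each interacts with itself for $L^2<|\sigma|<L^4$. These scales produce the coefficient $2$ in \eqref{limit_system}.

\emph{Step 1: lifting.} Let $L$ be large. For $a=\sum_na_n(\xi,Y)e^{in\cdot y}$ in the algebra $\mathcal H=H^3(\R_\xi\times\T^2_y\times\R^2_Y)$, set
\[ E_La(x,y)=\frac1{\sqrt{2\pi}}\int_\R e^{ix\xi/\sqrt L}\,a(\xi,y,y/L^2)\dd\xi,\qquad(x,y)\in\R\times\R^2. \]
Plancherel's theorem gives
\begin{equation}\label{E_bound}
\|E_La\|_{L^2(\R^3)}\le L^{9/4}\sum_n\|a_n\|_{L^2}\lesssim L^{9/4}\|a\|_{\mathcal H}.
\end{equation}
For $\sigma\ne0$ consider the unitary operator
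\[ S_\sigma=\exp\Big(-\frac{iL}{4\sigma}\partial_\xi^2+i\sigma(\nabla_y+L^{-2}\nabla_Y)^2\Big) \]
on $\mathcal H$. The formula for the Schrödinger kernel in the variable $x$ gives
\begin{equation}\label{far_field}
e^{i\sigma\Delta}E_La(x,y)=\Big(\frac L{2i\sigma}\Big)^{1/2}e^{\frac{ix^2}{4\sigma}}\,(S_\sigma a)\Big(\frac{\sqrt L\,x}{2\sigma},y,\frac y{L^2}\Big).
\end{equation}
Consequently $\cT(E_La)=(L\log L)\,E_L\cR_L(a,a,a)$, where
\[ \cR_L(a,a',a'')=\frac1{2\log L}\int_\R S_\sigma^{-1}\big(S_\sigma a\ \overline{S_\sigma a'}\ S_\sigma a''\big)\frac{\mathrm d\sigma}{|\sigma|}. \]

\emph{Step 2: uniform bounds.} We claim that
\begin{equation}\label{tails}
\int_{|\sigma|\notin[L,L^4]}\|S_\sigma a\|_{L^\infty}^2\frac{\mathrm d\sigma}{|\sigma|}\lesssim\|a\|_{\mathcal H}^2.
\end{equation}
Take the Fourier transform of $a$ in the four variables $(y,Y)$. Its norm in $L^1(\Z^2\times\R^2;L^2_\xi)$ is $O(\|a\|_{\mathcal H})$. By the one-dimensional estimate in \eqref{euclid_strichartz}, $\|S_\sigma a\|_{L^\infty}\le\omega_1(L/\sigma)$ for a function $\omega_1$ with $\|\omega_1\|_{L^4(\R)}\lesssim\|a\|_{\mathcal H}$. If we transform in $(\xi,y,Y_2)$ instead, $S_\sigma$ acts in $Y_1$ as $e^{i\sigma L^{-4}\partial_{Y_1}^2}$, up to a phase and a translation. So $\|S_\sigma a\|_{L^\infty}\le\omega_2(\sigma/L^4)$, with the same bound on $\omega_2$. Since $\int_{|t|>1}\omega_j(t)^2\,\mathrm dt/|t|\lesssim\|\omega_j\|_{L^4}^2$, the claim follows.

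By \eqref{tails} and the product estimate $\|aa'\|_{\mathcal H}\lesssim\|a\|_{L^\infty}\|a'\|_{\mathcal H}+\|a\|_{\mathcal H}\|a'\|_{L^\infty}$, the range $|\sigma|\notin[L,L^4]$ contributes $O(1/\log L)$ to the norm of $\cR_L:\mathcal H^3\to\mathcal H$. The range $L\le|\sigma|\le L^4$ contributes $O(1)$. Thus $\cR_L$ is bounded uniformly in $L$.

\emph{Step 3: the limit.} Let $v$ be given by Lemma~\ref{toy_lemma}, let $w(\xi,Y)=\chi(|(\xi,Y)|)$, and define $a(\tau)$ by $a_n(\tau)=w\,v_n(w^2\tau)$ for $0\le\tau\le\tau_1$. These finitely many coefficients are smooth and compactly supported, and they solve \eqref{limit_system} at each point $(\xi,Y)$. Fix a small $\epsilon>0$. The errors below are measured in $\mathcal H$ and are uniform in $\tau$.

For $L^{1+\epsilon}\le|\sigma|\le L^{2-\epsilon}$ we can replace $S_\sigma$ by $e^{i\sigma\Delta_y}$, with an error $O(L^{-\epsilon})$. Then $S_\sigma^{-1}(|S_\sigma a|^2S_\sigma a)$ becomes
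\[ \sum_{n_1-n_2+n_3=n}e^{-i\sigma(|n_1|^2-|n_2|^2+|n_3|^2-|n|^2)}\,a_{n_1}\overline{a_{n_2}}a_{n_3}\,e^{in\cdot y}. \]
The oscillating terms have integral $O(1/L)$ against $\mathrm d\sigma/|\sigma|$. So this range contributes
\[ (1-2\epsilon)\sum_n\sum_{\Gamma(n)}a_{n_1}\overline{a_{n_2}}a_{n_3}e^{in\cdot y}+o(1) \]
to $\cR_L(a,a,a)$.

For $L^{2+\epsilon}\le|\sigma|\le L^{4-\epsilon}$ we can replace $S_\sigma$ by $\exp(i\sigma\Delta_y+2i\sigma L^{-2}\nabla_y\cdot\nabla_Y)$, again with an error $O(L^{-\epsilon})$. This operator multiplies $a_n$ by a phase and translates it in $Y$ by $2\sigma L^{-2}n$. For large $L$ the translated coefficients have disjoint supports. So this range contributes $(2-2\epsilon)\sum_n|a_n|^2a_ne^{in\cdot y}+o(1)$.

The other values of $\sigma$ contribute $O(\epsilon)+O(1/\log L)$. As $\epsilon$ is arbitrary, $i\partial_\tau a-\cR_L(a,a,a)\to0$ in $C([0,\tau_1];\mathcal H)$. Let $a^L$ solve $i\partial_\tau a^L=\cR_L(a^L,a^L,a^L)$ with $a^L(0)=a(0)$. By Step 2 and Gronwall's lemma, $a^L$ exists on $[0,\tau_1]$ for large $L$, and $a^L\to a$ in $C([0,\tau_1];\mathcal H)$.

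\emph{Step 4: conclusion.} The function $\varphi_L(\tau)=E_La^L(\tau L\log L)$ solves \eqref{CR} in $L^2$ up to the time $\tau_*=\tau_1/(L\log L)$. Its $Z$ norm is bounded on $[0,\tau_*]$ by \eqref{far_field} and \eqref{tails}, and $\varphi_L(0)\in\cS$. By \eqref{T_bounds} it coincides with the $H^2$ solution, which therefore exists on $[0,\tau_*]$.

The Fourier transform of the $n$-th term of $E_La(\tau)$ is a rescaled Schwartz function concentrating at $(0,n)$. Hence, for each continuous multiplier $m$ of polynomial growth,
\[ L^{-9/2}\|m(D)E_La(\tau)\|_{L^2}^2\longrightarrow\sum_n|m(0,n)|^2\|a_n(\tau)\|_{L^2}^2. \]
At $\tau=0$ we take $m=|\cdot|^r$. At $\tau=\tau_1$ we take the bounded multiplier $m=\min(|\cdot|,\max_\Lambda|n|)^r$, and use \eqref{E_bound} to pass from $a$ to $a^L$. This gives
\begin{align*}
\lim_{L\to\infty} L^{-9/2}\|\varphi_L(0)\|_{\dot H^r}^2&=\|w\|_{L^2}^2\sum|n|^{2r}|v_n(0)|^2,\\
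\liminf_{L\to\infty} L^{-9/2}\|\varphi_L(\tau_*)\|_{\dot H^r}^2&\ge|\{w=1\}|\sum|n|^{2r}|v_n(\tau_1)|^2.
\end{align*}
Since $w$ is fixed, Lemma~\ref{toy_lemma} proves the theorem.\qed

\subsection{Nonlinearities with a threshold}
A \emph{step} is a smooth nondecreasing function $g$ on $[0,\infty)$ that vanishes near $0$ and is constant near infinity. Let $\theta_q=q^{-3}$ for odd $q$ and $\theta_q=8q^{-3}$ for even $q$. Writing all fractions in lowest terms, we define
\[ G_g(z)=\sum_{a/q\in\Q/\Z}g(\theta_q|z|^2)\,z,\qquad\cT_g=\cT_{G_g}. \]
The sum is locally finite. The constant $c_*=\sum_{a/q\in\Q/\Z}\theta_q$ is finite, so $G_g$ satisfies \eqref{cubic_bounds} with $C_1\lesssim\sup_\rho(|g'(\rho)|+\rho|g''(\rho)|)$.

\begin{proposition}\label{profile_prop}
For all $\delta,M>0$ there are a step $g$ and a solution $\varphi\in C([0,\tau_*];H^2)$ of $i\partial_\tau\varphi=\cT_g(\varphi)$ such that $\|\varphi(0)\|_{\dot H^s}<\delta$ and $\|\varphi(\tau_*)\|_{\dot H^s}>M+1$.
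\end{proposition}

\begin{proof}
By Theorem~\ref{CR_theorem} and the symmetry $\varphi\mapsto c\varphi(c^2\tau)$, some solution $\varphi$ of \eqref{CR} satisfies both inequalities. Consider the steps
\[ g_\epsilon(\rho)=\frac1{c_*}\int_0^\rho\chi(\epsilon r)\big(1-\chi(r/\epsilon)\big)\dd r. \]
The functions $G_{g_\epsilon}$ satisfy \eqref{cubic_bounds} uniformly, and they converge pointwise to $|z|^2z$ as $\epsilon\to0$. By dominated convergence, $\cT_{g_\epsilon}(\varphi)\to\cT(\varphi)$ in $L^1([0,\tau_*];L^2)$.

Let $\varphi_\epsilon$ solve $i\partial_\tau\varphi_\epsilon=\cT_{g_\epsilon}(\varphi_\epsilon)$ with $\varphi_\epsilon(0)=\varphi(0)$. As long as $\tau\le\tau_*$ and $\|\varphi_\epsilon-\varphi\|_{H^1}\le1$, \eqref{T_bounds} and Gronwall's lemma give $\|\varphi_\epsilon\|_{H^2}\lesssim1$ and $\|\varphi_\epsilon-\varphi\|_{L^2}=o(1)$. By interpolation $\|\varphi_\epsilon-\varphi\|_{H^s}=o(1)$. A continuity argument extends this to all of $[0,\tau_*]$, and we take $\epsilon$ small.
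\end{proof}

\section{Generic growth of Sobolev norms}\label{instability_section}

Theorem~\ref{main_theorem} will follow from the next proposition.

\begin{proposition}\label{instability_prop}
Let $V_0\in\cV$ be constant near infinity, let $v_0$ be a trigonometric polynomial, and let $\delta,M>0$. There are $V_N\to V_0$ in $\cV$ and smooth data $u_{0,N}$ such that, for all large $N$, we have $\|u_{0,N}-v_0\|_{H^s}<\delta$ and the solution of \eqref{NLS} with $f=f_*+V_N$ and datum $u_{0,N}$ satisfies $\sup_{t\ge0}\|u(t)\|_{H^s}>M$.
\end{proposition}

\subsection{Averaging over one period}
For $\psi\in\cS$ and $N\in\N^*$, let $\Pi_N\psi(x)=\sum_{m\in\Z^3}\psi(N(x+2\pi m))$. Its Fourier coefficients are $(2\pi N)^{-3}\mathcal F\psi(k/N)$. Hence $e^{i\sigma N^{-2}\Delta}\Pi_N=\Pi_Ne^{i\sigma\Delta}$. By convergence of Riemann sums,
\begin{equation}\label{riemann}
N^{\frac32-r}\|\Pi_N\psi\|_{H^r(\T^3)}\longrightarrow\|\psi\|_{\dot H^r(\R^3)}\qquad(r\ge0),
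\end{equation}
uniformly on bounded subsets of $\cS$. The limit also holds for $r<0$ if $\mathcal F\psi$ vanishes near the origin.

The next lemma rests on the Talbot effect. Its first half is a form of Bourgain's kernel bound \cite{B93}, which Ionescu and Pausader \cite{IP} used to show that a bubble is negligible shortly after it has focused. Here we add up all the refocusings.

\begin{lemma}\label{averaging_lemma}
Let $g$ be a step and $\mathcal B$ a bounded subset of $\cS$. Then $\cT_g(\mathcal B)$ is bounded in $\cS$, and uniformly for $\psi\in\mathcal B$,
\[ \Big\|N^2\int_0^{2\pi}e^{-it\Delta}F_g(e^{it\Delta}\Pi_N\psi)\dd t-\Pi_N\cT_g(\psi)\Big\|_{L^2(\T^3)}=o(N^{-3/2}). \]
\end{lemma}

\begin{proof}
Let $\Psi_\sigma=e^{i\sigma\Delta}\psi$. Uniformly for $\psi\in\mathcal B$ we have
\begin{equation}\label{decay}
|\Psi_\sigma(x)|\lesssim\langle\sigma\rangle^{-3/2}\big\langle x/\langle\sigma\rangle\big\rangle^{-4}.
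\end{equation}
Since $g$ vanishes near $0$, for $Q$ large enough we get
\begin{equation}\label{finite_sum}
\cT_g(\psi)=\sum_{a/q\in\Q/\Z,\ q\le Q}\ \int_{-Q}^Qe^{-i\sigma\Delta}\big(g(\theta_q|\Psi_\sigma|^2)\Psi_\sigma\big)\dd\sigma.
\end{equation}
This proves the first claim.

The symbol $e^{-2\pi ia|k|^2/q}$ is $q$-periodic in $k$. Therefore
\[ e^{2\pi i\frac aq\Delta}w=\sum_{j\in(\Z/q\Z)^3}\gamma_j\,w\Big(\cdot-\frac{2\pi j}q\Big),\qquad\gamma_j=q^{-3}\sum_{k\in(\Z/q\Z)^3}e^{2\pi i(j\cdot k-a|k|^2)/q}. \]
A one-dimensional Gauss sum has modulus $\sqrt q$ if $q$ is odd, and modulus $0$ or $\sqrt{2q}$ if $q$ is even. So $|\gamma_j|^2\in\{0,\theta_q\}$. For $t=2\pi a/q+\sigma/N^2$ we obtain
\begin{equation}\label{talbot}
e^{it\Delta}\Pi_N\psi(x)=\sum_{j\in\Z^3}\gamma_j\Psi_\sigma\Big(Nx-\frac{2\pi Nj}q\Big).
\end{equation}
By Dirichlet's theorem, every $t$ has such a representation with $q\le N$ and $|\sigma|\le2\pi N/q$. The spacing $2\pi N/q$ in \eqref{talbot} is then at least $\langle\sigma\rangle/2$, and \eqref{decay} gives $\|e^{it\Delta}\Pi_N\psi\|_{L^\infty}\lesssim(q\langle\sigma\rangle)^{-3/2}$. After increasing $Q$, we see that $F_g(e^{it\Delta}\Pi_N\psi)$ vanishes outside the windows $|t-2\pi a/q|\le Q/N^2$, $q\le Q$. For large $N$ these windows are disjoint modulo $2\pi$.

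Inside a window, at each $x$, the moduli of all terms of \eqref{talbot} but one add up to $O(N^{-10})$. The function $F_g$ is Lipschitz with $F_g(0)=0$, and $F_g(\gamma_jz)=\gamma_jg(\theta_q|z|^2)z$. Hence, uniformly in $x$,
\[ F_g(e^{it\Delta}\Pi_N\psi)=e^{2\pi i\frac aq\Delta}\,\Pi_N\big(g(\theta_q|\Psi_\sigma|^2)\Psi_\sigma\big)+O(N^{-10}). \]
We apply $e^{-it\Delta}$, integrate over the windows, and compare with \eqref{finite_sum}.
\end{proof}

\subsection{Choice of the perturbation}
We begin the proof of Proposition~\ref{instability_prop}. Let $g$, $\varphi$ and $\tau_*$ be given by Proposition~\ref{profile_prop}, and let $c>0$ be such that $g=0$ on $[0,c^2]$. By duality, there is $\Theta\in\cS$ with $\mathcal F\Theta$ vanishing near $0$, $\|\Theta\|_{\dot H^{-s}}=1$ and $|\langle\varphi(\tau_*),\Theta\rangle|>M+1$.

Let $\eta>0$ be a small number, to be fixed at the end. The operators $\chi(|x|/L)\chi(|D|/L)$ map $L^2$ continuously into $\cS$, and they converge strongly to the identity on $L^2$ and on $H^2$ as $L\to\infty$. Applying one of them to $\varphi$ and using \eqref{T_bounds}, we obtain $\psi\in C^1([0,\tau_*];\cS)$ such that, for all $\tau$,
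\begin{equation}\label{psi}
\|\psi-\varphi\|_{H^2}\le1,\quad\|i\partial_\tau\psi-\cT_g(\psi)\|_{L^2}\le\eta,\quad\|\psi(0)\|_{\dot H^s}<\delta,\quad|\langle\psi(\tau_*),\Theta\rangle|>M+1.
\end{equation}
From now on, \emph{implicit constants are independent of $N$ and $\eta$}, the estimates hold for $N$ large depending on $\eta$, and $o(1)$ refers to $N\to\infty$ with $\eta$ fixed. Set
\[ A=N^\nu,\qquad R=\ell(A)^{1/2},\qquad\kappa=RA^{p-1},\qquad\eps=\kappa N^{-2}. \]
Then $R\to\infty$, and $\eps\to0$ because $(p-1)\nu<2$. We define
\[ V_N(\rho)=V_0(\rho)+\kappa\,g(\rho/A^2),\qquad u_{0,N}=v_0+A\,\Pi_N\psi(0). \]
For large $N$ we have $V_N\in\cV$, and $|V_N-V_0|_k\lesssim_kR/\ell(c^2A^2)\to0$. By \eqref{riemann}, $\|u_{0,N}-v_0\|_{H^s}<\delta$.

Suppose that, for infinitely many $N$, the solution satisfies
\begin{equation}\label{absurd}
\sup_{t\ge0}\|u(t)\|_{H^s}\le M.
\end{equation}
We restrict to these $N$, and derive a contradiction at the time $T=2\pi n_*$, where $n_*=\lfloor\tau_*/\eps\rfloor$. We write $I_n=[2\pi n,2\pi(n+1)]$.

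The function $f_0=f_*+V_0$ is of order $p$ and does not depend on $N$. The nonlinearity is $F_0+F_1$, where $F_1(z)=\kappa AF_g(z/A)$. The function $F_1$ vanishes for $|z|\le cA$ and has Lipschitz constant $O(\kappa)$. Let $\alpha_0(t)$ be as in Proposition~\ref{smoothing_prop}. It is real, and it is bounded by \eqref{absurd}. We replace $u$ by $u\exp(i\int_0^t\alpha_0)$, which changes neither $\alpha_0$ nor \eqref{absurd}. Using Proposition~\ref{cauchy_prop}, we then have
\begin{equation}\label{gauged}
i\partial_tu+\Delta u=\big(F_0(u)-\alpha_0u\big)+F_1(u),\qquad\sup_{n\ge0}\|u\|_{X^s(I_n)}\lesssim1.
\end{equation}
We split $u=U+B$, where
\begin{align*}
i\partial_tU+\Delta U&=F_1(u),&U(0)&=A\,\Pi_N\psi(0),\\
i\partial_tB+\Delta B&=F_0(u)-\alpha_0u,&B(0)&=v_0.
\end{align*}

\subsection{The background does not concentrate}
We have $|DF_g(z)|+|z||D^2F_g(z)|\lesssim|z|^{2/\nu}$. So Lemma~\ref{moser_lemma} gives
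\[ \|F_1(u)\|_{H^s}\lesssim\kappa\,(\|u\|_{L^\infty}/A)^{2/\nu}\|u\|_{H^s}. \]
Since $A^{2/\nu}=N^2$, \eqref{str_b} and \eqref{gauged} yield $\|F_1(u)\|_{L^1(I_n;H^s)}\lesssim\eps$. Therefore $U$, and with it $B$, is $O(1)$ in $H^s$ on $[0,T]$. In particular
\begin{equation}\label{B_high}
\|(1-P_{\le RN})B(t)\|_{L^2}\lesssim(RN)^{-s}=o(N^{-s}),\qquad0\le t\le T.
\end{equation}
For the other frequencies we cut $[0,t]$ into $O(1/\eps)$ intervals of length at most $2\pi$, and apply Proposition~\ref{smoothing_prop} on each of them:
\begin{equation}\label{B_low}
\|P_{\le RN}B(t)\|_{L^\infty}\lesssim1+\eps^{-1}(RN)^{p\nu-2}=1+R^{p\nu-3}A=o(A),\qquad0\le t\le T.
\end{equation}
Since $AN^{-3/2}=N^{-s}$, these two bounds show that, uniformly for $0\le t\le T$,
\begin{equation}\label{B_local}
\|B(t)\|_{L^2(\Omega)}=o(N^{-s})\qquad\text{for all sets }\Omega\subset\T^3\text{ with }|\Omega|\lesssim N^{-3}.
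\end{equation}

\subsection{Gronwall argument}
For $0\le n\le n_*$ put
\[ W_n(t)=Ae^{it\Delta}\Pi_N\psi(n\eps),\qquad d_n=N^s\|U(2\pi n)-A\,\Pi_N\psi(n\eps)\|_{L^2}. \]
Recall that $e^{2\pi i\Delta}$ is the identity. We have $d_0=0$, and $\|W_n\|_{X^s(I_n)}\lesssim1$ by \eqref{riemann} and \eqref{psi}.

Let $n<n_*$ and $t\in I_n$. Both $F_1(u)$ and $F_1(W_n)$ vanish outside
\[ \Omega(t)=\{|u(t)|>cA\}\cup\{|W_n(t)|>cA\}. \]
By \eqref{str_b} and Chebyshev's inequality, $|\Omega(t)|\lesssim A^{-3/\nu}=N^{-3}$. For the same reason, $|\Omega(t)|=0$ outside a set of times of measure $O(A^{-2/\nu})=O(N^{-2})$.

By Hölder's inequality, $\|u(t)\|_{L^2(\Omega(t))}\lesssim|\Omega(t)|^{\frac12-\frac\nu3}\lesssim N^{-s}$. Hence $\|F_1(u)\|_{L^1(I_n;L^2)}\lesssim\eps N^{-s}$, and so
\[ N^s\|U-W_n\|_{L^\infty(I_n;L^2)}\le d_n+O(\eps). \]
Now $|F_1(u)-F_1(W_n)|\lesssim\kappa\,\mathbf 1_{\Omega(t)}(|U-W_n|+|B|)$. Together with \eqref{B_local}, this gives
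\begin{equation}\label{lipschitz}
N^s\|F_1(u)-F_1(W_n)\|_{L^1(I_n;L^2)}\lesssim\eps\,(d_n+o(1)).
\end{equation}
On the other hand, uniformly in $n$,
\begin{align*}
U(2\pi(n+1))&=U(2\pi n)-i\int_{I_n}e^{-it\Delta}F_1(u)\dd t,\\
\int_{I_n}e^{-it\Delta}F_1(W_n)\dd t&=\eps A\,\Pi_N\cT_g(\psi(n\eps))+o(\eps N^{-s})&&\text{in }L^2,\\
\psi((n+1)\eps)&=\psi(n\eps)+\eps\,\partial_\tau\psi(n\eps)+o(\eps)&&\text{in }\cS.
\end{align*}
The second line is Lemma~\ref{averaging_lemma}. The residual $i\partial_\tau\psi-\cT_g(\psi)$ stays in a bounded subset of $\cS$, so \eqref{riemann} applies to it. Combining the three lines with \eqref{lipschitz} and \eqref{psi}, we get
\[ d_{n+1}\le(1+C\eps)d_n+\eps(\eta+o(1)). \]
Since $n_*\eps\le\tau_*$, it follows that $d_{n_*}\lesssim\eta+o(1)$.

Finally we test $u(T)$ against $\Theta_N=N^3A^{-1}\Pi_N\Theta$. This function satisfies
\[ \|\Theta_N\|_{H^{-s}}\to1,\qquad\|\Theta_N\|_{L^2}\lesssim N^s,\qquad\|\Theta_N\|_{L^1}\lesssim A^{-1}. \]
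By \eqref{B_high} and \eqref{B_low}, $\langle B(T),\Theta_N\rangle\to0$. By \eqref{riemann} and polarization, $\langle A\,\Pi_N\psi(n_*\eps),\Theta_N\rangle\to\langle\psi(\tau_*),\Theta\rangle$. Therefore \eqref{absurd} and \eqref{psi} give
\[ M\ge\limsup_{N\to\infty}|\langle u(T),\Theta_N\rangle|\ge M+1-C\eta. \]
The constant $C$ does not depend on $\eta$. Choosing $\eta<1/C$ gives a contradiction, and Proposition~\ref{instability_prop} is proved.\qed

\subsection{Proof of Theorem \ref{main_theorem}}
We use the Baire argument of \cite{Ha}, with the nonlinearity as an additional variable. For $M\in\N^*$ let
\[ \mathcal O_M=\Big\{(V,u_0)\in\cV\times H^s:\ \sup_{t\ge0}\|u(t)\|_{H^s}>M\Big\}. \]
This set is open, by Proposition~\ref{cauchy_prop} and the lower semicontinuity of the $H^s$ norm on $L^2$. It is dense by Proposition~\ref{instability_prop}.

Let $(\mathcal U_i)$ be a countable basis of nonempty open subsets of $H^s$. The projection of $\mathcal O_M\cap(\cV\times\mathcal U_i)$ onto $\cV$ is open and dense. Let $\cV_{\mathrm{gen}}$ be the intersection of these projections over all $M$ and $i$. For $V\in\cV_{\mathrm{gen}}$, each slice $\mathcal O_M(V)=\{u_0:(V,u_0)\in\mathcal O_M\}$ is open and dense in $H^s$. So $\bigcap_M\mathcal O_M(V)$ is a dense $G_\delta$ set. Since solutions are bounded in $H^s$ on bounded time intervals, this is the set in the statement.\qed

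\section{Growth of discrete Sobolev norms}\label{discrete_section}

Equation \eqref{DNLS} is a finite-dimensional system that conserves the $L^2_h$ norm, so its solutions are global. We need a qualitative form of the continuum limit.

\begin{lemma}\label{limit_lemma}
Let $V\in\cV$, $f=f_*+V$, $u_0\in H^2(\T^3)$ and $T>0$. Let $u$ and $u_h$ solve \eqref{NLS} and \eqref{DNLS}, with $u_h(0)=Q_hu_0$. Then $\sup_{0\le t\le T}\|u_h(t)-Q_hu(t)\|_{L^2_h}\to0$ as $h\to0$.
\end{lemma}

\begin{proof}
Both $u$ and $F_f(u)$ are bounded in $H^2$ on $[0,T]$, so their Fourier series converge absolutely. Let $e_h=u_h-Q_hu$, and let $[0,T_h]\subset[0,T]$ be the largest interval on which $\|e_h\|_{L^\infty}\le1$. On this interval $u_h$ is bounded in $L^\infty$ uniformly in $h$. By Lemma~\ref{moser_lemma} and Gronwall's lemma, it is also uniformly bounded in $H^2_h$. Moreover
\[ i\partial_te_h+\Delta_he_h=F_f(u_h)-F_f(Q_hu)+r_h,\qquad r_h=F_f(Q_hu)-Q_hF_f(u)+(Q_h\Delta-\Delta_hQ_h)u. \]
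The norm $\|r_h(t)\|_{L^2_h}$ is uniformly bounded and tends to $0$ for each $t$. By Gronwall's lemma, $\sup_{[0,T_h]}\|e_h\|_{L^2_h}\to0$. Splitting the discrete Fourier series at a suitable frequency gives $\|e_h\|_{L^\infty}\lesssim\|e_h\|_{L^2_h}^{1/4}\|e_h\|_{H^2_h}^{3/4}$, which tends to $0$ uniformly on $[0,T_h]$. Hence $T_h=T$ for small $h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{discrete_theorem}]
Let $\mathcal O'_M$ be the set of $u_0\in H^s$ such that $\|u_h(t)\|_{H^s_h}>M$ for some $h$ and some $t\ge0$. It is open. If $u_0\in H^2$, then by Lemma~\ref{limit_lemma} each discrete Fourier coefficient of $u_h(t)$ converges to the corresponding coefficient of $u(t)$. Fatou's lemma gives $\liminf_{h\to0}\|u_h(t)\|_{H^s_h}\ge\|u(t)\|_{H^s}$. So $\mathcal O'_M$ contains $H^2\cap\mathcal O_M(V)$, which is dense in $H^s$.

On the dense $G_\delta$ set $\bigcap_M\mathcal O'_M$ we thus have $\sup_h\sup_{t\ge0}\|u_h(t)\|_{H^s_h}=\infty$. For each fixed $h$ the supremum in $t$ is finite, by conservation of the $L^2_h$ norm. Only finitely many mesh sizes exceed any given positive number, and the theorem follows.
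\end{proof}

\appendix
\section{Standard estimates}\label{appendix_section}

\subsection{Strichartz estimates}
For $q>\frac{10}3$ and $\lambda\ge1$ we have
\begin{equation}\label{torus_strichartz}
\|e^{it\Delta}P_{\le\lambda}\varphi\|_{L^q(I\times\T^3)}\lesssim\lambda^{\frac32-\frac5q}\|\varphi\|_{L^2(\T^3)}.
\end{equation}
This follows from \cite{B93,BD}, and is stated in this form in \cite[Theorem 1.1]{KV}. On Euclidean space, the Strichartz estimates of \cite{KT} and the embedding $W^{1,6}(\R^3)\subset L^\infty(\R^3)$ give
\begin{equation}\label{euclid_strichartz}
\|e^{it\partial_x^2}\varphi\|_{L^4(\R;L^\infty(\R))}\lesssim\|\varphi\|_{L^2(\R)},\qquad\|e^{it\Delta}\varphi\|_{L^2(\R;L^\infty(\R^3))}\lesssim\|\varphi\|_{H^1(\R^3)}.
\end{equation}

\subsection{Composition}

\begin{lemma}\label{moser_lemma}
Let $F:\C\to\C$ be $C^2$, with $F(0)=0$ and $|DF(z)|+R|D^2F(z)|\le\Lambda$ for $|z|\le R$. If $\|w\|_{L^\infty}\le R$, then $\|F(w)\|_{H^r}\lesssim_r\Lambda\|w\|_{H^r}$ for $0\le r\le2$, on $\R^3$ and on $\T^3$. The same holds in $H^2_h$, uniformly in $h$.
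\end{lemma}

\begin{proof}
The case $r=0$ is clear. Let $D_y=\delta_y+\delta_{-y}=-\delta_{-y}\delta_y$. Summation by parts gives
\[ \|\delta_yw\|_{L^4}^4=\int\overline w\ \delta_{-y}\big(|\delta_yw|^2\delta_yw\big)\lesssim R\,\|\delta_yw\|_{L^4}^2\|D_yw\|_{L^2}. \]
By Taylor's formula, $|D_yF(w)|\lesssim\Lambda|D_yw|+\Lambda R^{-1}(|\delta_yw|^2+|\delta_{-y}w|^2)$. Hence $\|D_yF(w)\|_{L^2}\lesssim\Lambda\|D_yw\|_{L^2}$. The choice $y=he_j$ gives the discrete statement, and letting $y\to0$ gives the case $r=2$. For $0<r<2$, square the inequality and integrate against $|y|^{-3-2r}\dd y$ over $\R^3$.
\end{proof}

\subsection{Lattice points}
For $v\in\Z^3\setminus\{0\}$, let $\gcd(v)$ be the greatest common divisor of its coordinates.

\begin{lemma}\label{counting_lemma}
For $R\ge1$, $v\in\Z^3\setminus\{0\}$ and $m\in\Z$,
\[ \#\{k\in\Z^3:\ |k|\le R,\ k\cdot v=m\}\lesssim R+R^2\frac{\gcd(v)}{|v|}.\qquad\text{Moreover}\quad\sum_{0<|v|\le R}\frac{\gcd(v)}{|v|}\lesssim R^2. \]
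\end{lemma}

\begin{proof}
Let $n$ be the number of points. If they are collinear, then $n\lesssim R$. Otherwise their convex hull, whose area is at most $\pi R^2$, splits into at least $n-2$ lattice triangles. Each triangle has area at least $|v|/(2\gcd(v))$, because the cross product of two of its sides is a nonzero integer vector parallel to $v$. This proves the first bound. The sum is at most $\sum_{d\ge1}\sum_{0<|v'|\le R/d}|v'|^{-1}\lesssim\sum_{d\ge1}R^2d^{-2}$.
\end{proof}

\end{document}
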